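\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pf}{\mathbf P}
\newcommand{\Ef}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lg}{|\log\varepsilon|}
\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A short proof of the long time Boltzmann--Grad limit for hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

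\begin{abstract}
We give a short proof of the theorem of Deng, Hani and Ma that a dilute gas of hard spheres follows the Boltzmann equation for as long as the solution keeps a Gaussian bound. We obtain the full statement: every dimension $d\ge2$, correlations of up to $\Lg$ particles, and an $L^1$ error $\eps^\theta$, here with $\theta=1/(25d)$.

The only expansion we use is Lanford's series, centered at the Boltzmann solution on finitely many time layers. We read its terms as realizations of a branching process and show that those with many recollisions are superexponentially unlikely. The proof needs no molecules, cutting algorithm, cluster expansion, truncated dynamics or bound on the number of collisions.
\end{abstract}
\maketitle

\section{Introduction}

Boltzmann's equation rests on the assumption that two particles about to collide are independent. Deducing this from Newton's laws is the kinetic half of Hilbert's sixth problem. Lanford \cite{Lan} did so for hard spheres in 1975, for a fraction of the mean free time. In 2024, Deng, Hani and Ma \cite{DHM} extended the result to the whole regular lifespan of the Boltzmann solution.

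Their proof encodes collision histories in diagrams and extracts a power of the particle diameter from each cycle, by means of a long combinatorial algorithm. This is more than the theorem requires. In this paper we prove the same theorem from a much weaker estimate, which has a short probabilistic proof.

\subsection{Setup and the main result}

Throughout, $d\ge2$, $\eps>0$ and $\mu=\eps^{-(d-1)}$. We write $z=(x,v)\in\Rb^{2d}$ and $Z_s=(z_1,\dots,z_s)$.

\begin{definition}[Dynamics]
The phase space of $s$ spheres is $\Dc_s=\{Z_s:|x_i-x_j|\ge\eps\text{ for }i\ne j\}$. The spheres move freely until two of them, with velocities $v$ and $w$, have centers $x$ and $x+\eps\omega$ with $|\omega|=1$. Their velocities then become
\begin{equation}\label{eq.coll}
v'=v+B\omega,\qquad w'=w-B\omega,\qquad B=(w-v)\cdot\omega.
\end{equation}
We call $|B|$ the \textbf{impulse} of the collision.
\end{definition}

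\begin{proposition}[Alexander \cite{Ale}]\label{prop.flow}
Outside a Lebesgue null subset of $\Dc_s$, the flow exists for all times. It has finitely many collisions in bounded time, and these are binary, non-grazing and at distinct times. The flow preserves Lebesgue measure.
\end{proposition}

\begin{definition}[Ensemble and correlation functions]
Let $f_0$ be a probability density on $\Rb^{2d}$. The \textbf{grand canonical} initial law is proportional to $(\mu^m/m!)f_0^{\otimes m}\dd Z_m$ on $\bigcup_{m\ge0}\Dc_m$. The \textbf{correlation functions} $f_s(t)$ are defined by
\[
\int\phi\,f_s(t)\dd Z_s=\mu^{-s}\,\mathbb E\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big).
\]
\end{definition}

Directly from the definition,
\begin{equation}\label{eq.insert}
f_s(0,Z_s)=\one_{\Dc_s}f_0^{\otimes s}(Z_s)\,\mathbb P(\text{no initial center lies within $\eps$ of any of }x_1,\dots,x_s).
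\end{equation}
Hence the number $\Nc$ of particles has factorial moments at most $\mu^s$. In particular $\|f_s(t)\|_{L^1}\le1$ and $\mathbb E\Nc^k\le(\mu+k)^k$.

The Boltzmann equation, which we understand in the mild sense, is
\begin{equation}\label{eq.bol}
(\partial_t+v\cdot\nabla_x)f=\int_{\Rb^d}\int_{\mathbb S^{d-1}}B_+\big(f(v')f(w')-f(v)f(w)\big)\dd\omega\dd w,\qquad f(0)=f_0.
\end{equation}
The initial data are measured in the norm\footnote{Any radius for which the balls cover $\Rb^d$ gives an equivalent norm. The radius is written as $1$ in \cite{DHM} and as $\sqrt d$ in \cite{DJW}.}
\[
\|g\|_{\mathrm{Bol}^\beta}=\sum_{k\in\mathbb Z^d}\ \sup_{|x-k|\le\sqrt d,\ v\in\Rb^d}e^{\beta|v|^2}|g(x,v)|.
\]

\begin{mainthm}[\cite{DHM}, Theorem 1]\label{th.main}
Let $\beta>0$, and let $f$ solve \eqref{eq.bol} on $[0,T]$, with
\[
\sup_{t\le T}\big\|e^{2\beta|v|^2}f(t)\big\|_{L^\infty}\le A,\qquad \|f_0\|_{\mathrm{Bol}^{2\beta}}+\|\nabla_xf_0\|_{\mathrm{Bol}^{2\beta}}\le B_0.
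\]
If $\eps$ is small enough in terms of $(d,T,\beta,A,B_0)$, then for all $t\in[0,T]$ and $s\le\Lg$,
\[
\big\|f_s(t)-\one_{\Dc_s}f(t)^{\otimes s}\big\|_{L^1(\Rb^{2ds})}\le\eps^{1/(25d)}.
\]
\end{mainthm}

\begin{remark}
The only outside results we use are Proposition \ref{prop.flow} and the classical flux formula \eqref{eq.flux}. We do not recover the intermediate bound $\eps^{c|H|}$ on the cumulants in \cite{DHM}; see \eqref{eq.cumbound} for the bound that replaces it.
\end{remark}

\subsection{Background and history}

\subsubsection{Short times}
Detailed accounts of Lanford's theorem are in \cite{CIP,GST}. Pulvirenti and Simonella \cite{PS} introduced the cumulants that we use, and estimated them by comparing interacting collision trees with trees that ignore each other. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS23,BGSS22} estimate clusters of trajectories by translating their pieces in the order in which they meet. We use both ideas.

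\subsubsection{Long times}
The strategy of \cite{DHM}, which comes from the work of Deng and Hani \cite{DH} on waves, is to divide time into layers and to expand only the cumulants into the earlier layers. We keep this strategy, together with its tower of logarithmic thresholds and its way of sharing one Gaussian weight among all layers. The argument of \cite{DHM} is surveyed in \cite{BGSS26}, its algorithm is studied in \cite{BC}, and it is extended to repulsive potentials in \cite{DJW}.

The work closest to ours is the OpenAI preprint \cite{OAI}. It treats stable $C^2$ potentials in dimension three, for fixed $s$ and without a rate, and uses no cutting algorithm. As outlined in its introduction, it discards crowded histories, selects many disjoint trees, and exposes them one at a time, hiding both outputs of a true scattering and only the new branch of a virtual one. Sections \ref{sec.crowd} and \ref{sec.contact} follow the same scheme, and we claim no priority for it. In \cite{OAI} it is applied to an inclusion--exclusion over interaction components on a second, much finer time mesh. Our contribution is to run it directly on Lanford's series, with no such expansion or mesh, and in a form that yields all of Theorem \ref{th.main}.

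\subsection{Main ideas of the proof}

\subsubsection{Tips}
We expand the cumulants backward through $L$ layers. Each added particle contributes a small factor $C/\sqrt L$. Each particle that passes from one layer to the next costs a large constant. Because of the centering, such a particle must have a line of descendants ending in a recollision or in a small error term. We call these endings \emph{tips}. So it suffices to gain an arbitrarily small \emph{constant} from each tip, and one power of $\eps$ overall.

\subsubsection{Why tips are rare}
We compare the expansion with a Yule process. A forest with many tips either has many disjoint subtrees that contain a tip, or has most of its branchings on a few paths. The second case is unlikely because of the time ordering. In the first case each subtree carries its own random velocity, so it is unlikely to hit anything, unless it starts very near another particle. A single inequality (Lemma \ref{lem.rate}) handles the long paths, these crowded starts, and the unbounded collision kernel.

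\subsubsection{Counting impulses instead of collisions}
Crowding is rare by Liouville's theorem. The obstacle is that many terms of Lanford's series can end at the same configuration, since two particles may collide many times. However, each term is weighted by the impulses of the collisions it selects, and the total impulse of $N$ spheres is $O(N^2)$ times their largest speed. For this reason we need neither the theorem of \cite{BFK} nor a limit on recollisions.

\subsubsection{Stopping the series}
Lanford's series holds for each realization of the gas. It terminates unless the gas contains a large collision tree with a single root, and the probability of this is bounded by terms of the same series. This replaces the truncated dynamics of \cite{DHM}.

\subsection{Parameters and notations}

\begin{enumerate}
\item \emph{Layers.} Fix $t\in[0,T]$ and a large integer $L$. Put $\tau=T/L$, $t_\ell=\ell t/L$ and $f^\ell=f(t_\ell)$. Each \textbf{layer} $[t_{\ell-1},t_\ell]$ has length at most $\tau$. Time is drawn upward, so ``above'' means later.
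\item \emph{Constants.} Constants $C$ depend only on $(d,T,\beta,A,B_0)$, and constants $C_*$ may also depend on $L$. We fix $L$ so that $C\sqrt\tau\le e^{-3}$ for the finitely many $C$ for which this is used. Then $\eps$ is taken small in terms of all fixed parameters.
\item \emph{Thresholds.} We set
\[
S_L=\lceil\Lg^2\rceil,\quad S_{\ell-1}=S_\ell^6,\quad \bar N=S_0^2,\quad R=\bar N^2,\qquad r=\eps^{1-1/(2d)},\quad h=r/(4R).
\]
Thus $R\le\Lg^{C_*}$ and $\mu r^d=\eps^{1/2}$.
\item \emph{Functions.} For a set $H$ of labels, $Z_H=(z_i)_{i\in H}$ and $f^{\otimes H}=\prod_{i\in H}f(z_i)$. We write $[s]=\{1,\dots,s\}$, and $\|\cdot\|$ is the $L^1$ norm on the relevant $\Dc_s$.
\end{enumerate}

\subsection{The rest of this paper}
Section \ref{sec.layer} treats one layer. Section \ref{sec.cum} gives the cumulant expansion and reduces Theorem \ref{th.main} to Proposition \ref{prop.main}. Section \ref{sec.yule} reduces this in turn to Proposition \ref{prop.rare}, which is proved in Sections \ref{sec.crowd} and \ref{sec.contact}.

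\section{Lanford's series on one layer}\label{sec.layer}

\subsection{Pseudo-trajectories}

\begin{definition}\label{def.pseudo}
Fix a layer and $s$ particles, called \textbf{roots}, with states $Z_s\in\Dc_s$ at time $t_\ell$. Choose times $t_\ell>u_1>\dots>u_n>t_{\ell-1}$, \textbf{parents} $a_j\in[s+j-1]$, and $(\omega_j,w_j)\in\mathbb S^{d-1}\times\Rb^d$.
\begin{enumerate}
\item \emph{Vertices.} Follow the hard sphere flow downward. At time $u_j$, if the parent has state $(x,v)$, add particle $s+j$ at $x+\eps\omega_j$ and put $B_j=(w_j-v)\cdot\omega_j$. If $B_j<0$, the vertex is a \textbf{loss} and the two velocities are $(v,w_j)$. If $B_j>0$, it is a \textbf{gain} and they are $(v',w_j')$, as in \eqref{eq.coll}. In both cases the two particles separate as time decreases.
\item \emph{Admissibility.} This \textbf{pseudo-trajectory} is \textbf{admissible} if no particle is added overlapping another, and its collisions are as in Proposition \ref{prop.flow}.
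\item \emph{Operators.} Integrating over admissible parameters, we define
\[
Q_ng(Z_s)=\sum_{a_1,\dots,a_n}\int g\big(Z_{s+n}(t_{\ell-1})\big)\prod_{j=1}^nB_j\dd u_j\dd\omega_j\dd w_j.
\]
The operator $|Q_n|$ has $|B_j|$ in place of $B_j$. The operator $Q_n^{\rm gh}$ is defined like $Q_n$, but for \textbf{ghosts}, which move freely between vertices and may overlap.
\end{enumerate}
\end{definition}

Read upward, a pseudo-trajectory is a hard sphere motion in which a particle is removed at certain collisions. The removal comes just after the velocities change for a gain, and just before for a loss. Let $\Omega_{s,n}\subset\Dc_{s+n}$ be the set of configurations at time $t_{\ell-1}$ from which the last $n$ particles can be removed in this way, in some order.

For almost every starting configuration there are finitely many such motions, all admissible. This follows from Proposition \ref{prop.flow} by induction on the number of particles, because what remains after a removal is part of the configuration at a nearby rational time, transported freely.

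The flow preserves Lebesgue measure. Its flux through the contact surface of a pair is $\eps^{d-1}|B|\dd u\dd\omega\dd w$ times Lebesgue measure in the other particles, and \eqref{eq.coll} preserves this flux. Applying this once for each vertex gives the classical \textbf{flux formula} (see \cite{CIP,Sim}): for fixed parents and signs, and any function $\Phi\ge0$ of the pseudo-trajectory,
\begin{equation}\label{eq.flux}
\int\Phi\dd Z_s\prod_{j=1}^n|B_j|\dd u_j\dd\omega_j\dd w_j=\mu^n\int\Big(\sum\Phi\Big)\dd Z_{s+n}.
\end{equation}
The sum is over the pseudo-trajectories with these parents and signs whose lower end is $Z_{s+n}$. Free transport also preserves Lebesgue measure, so \eqref{eq.flux} holds equally when some particles are ghosts or are dropped at fixed times.

For a symmetric function $g$ on $\Dc_{s+n}$, put $\alpha_{s,n}(g)=\frac{\mu^n}{n!}\int_{\Omega_{s,n}}|g|$. By \eqref{eq.flux},
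\begin{equation}\label{eq.alpha}
\alpha_{s,n}(g)\le\min\big(\mu^n\|g\|,\ \big\||Q_n||g|\big\|\big).
\end{equation}

\subsection{Truncating the series}

The next lemma is a pathwise form of the Duhamel series, related to the expansions in \cite{GRS}. Its proof also uses the backward clusters of \cite{APST}.

\begin{lemma}\label{lem.trunc}
The operator $Q_n$ extends to symmetric $g\in L^1$, with $\|Q_ng\|\le2^n\alpha_{s,n}(g)$. Write $\alpha_{s,n}=\alpha_{s,n}(f_{s+n}(t_{\ell-1}))$. For all integers $s,m,\Lambda\ge1$,
\[
\Big\|f_s(t_\ell)-\sum_{n\le m}Q_nf_{s+n}(t_{\ell-1})\Big\|\le\sum_{m<n\le s\Lambda-s}2^n\alpha_{s,n}+9(\mu+2s+2m)^{s+m}\Big(\mu\sum_{\Lambda\le n<2\Lambda}\alpha_{1,n}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
\textbf{Proof part 1: a pathwise identity.} Fix $\phi$ on $\Dc_s$ with $|\phi|\le1$, a finite hard sphere system, and an $s$-tuple $I$ of its particles. For a set $J\supset I$, consider the pseudo-trajectories that start at time $u$ from the true states of $J$ and remove exactly $J\setminus I$ before $t_\ell$. Let $\phi_J(u)$ be the sum over them of $(-1)^{\#\text{losses}}$ times $\phi$ of the final states. We claim that $\sum_{J\supset I}\phi_J(u)$ does not depend on $u$.

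Each term is constant between true collisions. Let $[\,\cdot\,]$ denote the value just after a true collision of $i$ and $j$, minus the value just before. If $J$ contains both particles, the pseudo-trajectories with a gain or a loss at this collision give
\[
[\phi_J]=-\sum_{l\in\{i,j\}\setminus I}[\phi_{J\setminus\{l\}}].
\]
These terms cancel the jumps of the sets that contain exactly one of $i,j$, and the other sets do not jump. This proves the claim. Comparing $u=t_\ell$ with $u=t_{\ell-1}$ gives
\begin{equation}\label{eq.path}
\phi(Z_I(t_\ell))=\sum_{J\supset I}\phi_J(t_{\ell-1}).
\end{equation}

For $|J|=s+n$, the term $\phi_J(t_{\ell-1})$ is a function $\phi_n$ of $Z_J(t_{\ell-1})$, supported in $\Omega_{s,n}$. Apply \eqref{eq.path} to each subsystem of $J$ that contains $I$, evolving in isolation. M\"obius inversion then gives $|\phi_n|\le2^n$. By \eqref{eq.flux}, $\int\phi\,Q_ng=\frac{\mu^n}{n!}\int\phi_ng$, which proves the first assertion.

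\textbf{Proof part 2: termination.} Let $G$ be the event that no tuple of particles of the gas at time $t_{\ell-1}$ lies in $\Omega_{1,n}$ for some $\Lambda\le n<2\Lambda$. Then $\mathbb P(G^c)\le\mu\sum_{\Lambda\le n<2\Lambda}\alpha_{1,n}$. We claim that on $G$ only sets with $|J|\le s\Lambda$ contribute to \eqref{eq.path}.

Take a pseudo-trajectory with $s$ roots and more than $s\Lambda$ particles, and read it upward. Call its collisions and vertices \emph{encounters}. Give each particle the set consisting of itself, and at each encounter give both particles the union of their sets. Every particle ends in the set of some root. So there is a first encounter that produces a set $J'$ with $|J'|>\Lambda$, and $|J'|\le2\Lambda$.

Follow downward a particle that survives this encounter. Whenever a followed particle encounters an unfollowed one, follow that one as well. The particles eventually followed are those of $J'$. Each such encounter serves as a vertex: a loss if it was a loss, and a gain otherwise. An encounter of two followed particles is a collision, since both are present above it. Letting the first particle move freely up to $t_\ell$, we obtain a pseudo-trajectory with one root and particle set $J'$. This is impossible on $G$.

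\textbf{Proof part 3: conclusion.} Sum \eqref{eq.path} over $I$, subtract the terms with $n\le m$, multiply by $\mu^{-s}$, and take expectations. On $G$, the remaining terms contribute at most $\sum_{m<n\le s\Lambda-s}2^n\alpha_{s,n}$. On $G^c$, the difference is at most $\Nc^s+\sum_{n\le m}2^n\Nc^{s+n}/n!\le9\Nc^{s+m}$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{The Boltzmann solution}

Define
\[
\Psi(x)=\sup_{y,v}e^{-|x-y|+2\beta|v|^2}\big(|f_0|+|\nabla_xf_0|\big)(y,v).
\]
The assumptions on $f_0$ give $\Psi\le C$ and $C^{-1}\le\int\Psi\le C$. Moreover $\Psi(x)\le e^{|x-y|}\Psi(y)$. For $\ell\ge1$, put
\begin{equation}\label{eq.defg}
\tilde f^\ell_n=Q_n^{\rm gh}(f^{\ell-1})^{\otimes(n+1)},\qquad g^\ell=\sum_{n\ge0}\tilde f_n^\ell-f^\ell.
\end{equation}

\begin{lemma}\label{lem.bol}
The functions $|f^\ell|$, $e^{3n}|\tilde f_n^\ell|$ and $\eps^{-1}|g^\ell|$ are all bounded by $C_*\Psi(x)e^{-\beta|v|^2}$.
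\end{lemma}

\begin{proof}
Put $\beta_\ell=(2-\ell/L)\beta$. For a ghost tree with root $(x,v)$, let $\Ec=|v|^2+\sum_j|w_j|^2$. This is the sum of the squared speeds at the bottom of the layer. We have $\sum_{a_j}|B_j|\le(n+\sqrt{n\Ec})(1+|w_j|)$, and the times fill a volume at most $\tau^n/n!$. Also
\[
\frac{(n+\sqrt{n\Ec})^n}{n!}\,e^{\tau\sqrt\Ec-\beta\Ec/L}\le C_*(C\sqrt L)^n.
\]
Since $\tau\sqrt L=\sqrt{T\tau}$, it follows that
\begin{equation}\label{eq.lanford}
\sum_{a_1,\dots,a_n}\int e^{\tau\sqrt\Ec-\beta_{\ell-1}\Ec}\prod_j|B_j|\dd u_j\dd\omega_j\dd w_j\le C_*(C\sqrt\tau)^ne^{-\beta_\ell|v|^2}.
\end{equation}

Let $Q_n^0$ be $Q_n^{\rm gh}$ with $\eps=0$. Iterating \eqref{eq.bol} gives $f^\ell=\sum_nQ_n^0(f^{\ell-1})^{\otimes(n+1)}$. Indeed, the remainder tends to zero by \eqref{eq.lanford} and the bound $|f|\le Ae^{-2\beta|v|^2}$. We now show by induction on $\ell$ that
\[
|f^\ell(x,v)|+\frac{|f^\ell(x+y,v)-f^\ell(x,v)|}{|y|e^{|y|}}\le C_*\Psi(x)e^{-\beta_\ell|v|^2}.
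\]
This holds for $\ell=0$. In a tree, every particle ends within $\tau\sqrt\Ec+n\eps$ of $x$. Bound one of the $n+1$ factors $f^{\ell-1}$ by the induction hypothesis and the others by $Ae^{-2\beta|v|^2}$. Then \eqref{eq.lanford} gives the bounds on $f^\ell$ and $\tilde f_n^\ell$.

Translating the root by $y$ translates the whole tree. Changing one factor at a time, and using the induction hypothesis on that factor, we get the bound on differences. Finally, passing from $Q_n^0$ to $Q_n^{\rm gh}$ keeps all velocities and moves each particle by at most $n\eps$. So the same telescoping bounds $g^\ell$.
\end{proof}

\section{The cumulant expansion}\label{sec.cum}

\subsection{Cumulants}

Let $E=(E_J)$ be a family of symmetric functions, and set
\[
F_\ell[E]_H=\sum_{J\subset H}(f^\ell)^{\otimes(H\setminus J)}E_J.
\]
We write $E_s$ for $E_{[s]}$. The \textbf{cumulants} are defined on $\Dc_{|H|}$ by $E^\ell_\varnothing=1$ and
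\begin{equation}\label{eq.cum}
E_H^\ell=\sum_{J\subset H}(-f^\ell)^{\otimes(H\setminus J)}f_{|J|}(t_\ell,Z_J),\qquad\text{so that}\qquad f_s(t_\ell)=F_\ell[E^\ell]_{[s]}\ \text{ on }\Dc_s.
\end{equation}

The initial cumulants are treated as in \cite{OAI}; see also \cite{PS}. By \eqref{eq.insert}, $|E^0_H|$ equals $f_0^{\otimes H}$ times the probability that every ball $B(x_i,\eps)$, $i\in H$, contains a center. The $x_i$ are $\eps$-separated, so $m=\lceil5^{-d}|H|\rceil$ of these balls are disjoint. Since $f_m(0)\le f_0^{\otimes m}$ and $\mu\eps^d=\eps$, we get
\begin{equation}\label{eq.init}
|E_H^0|\le(C\eps)^{\lceil5^{-d}|H|\rceil}f_0^{\otimes H}.
\end{equation}

In \eqref{eq.cum}, substitute $-f^\ell=g^\ell-\sum_n\tilde f^\ell_n$ and Lanford's series, and keep the terms with at most $S_\ell^3$ vertices. This leads to the operator
\begin{equation}\label{eq.T}
(\Tc_\ell E)_H=\sum_{H=H_{\rm d}\sqcup H_{\rm g}\sqcup H_{\rm r}}(g^\ell)^{\otimes H_{\rm d}}\sum_{n+\sum_in_i\le S_\ell^3}\ \prod_{i\in H_{\rm g}}\big(-\tilde f^\ell_{n_i}(z_i)\big)\cdot Q_nF_{\ell-1}[E](Z_{H_{\rm r}}).
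\end{equation}
If $H_{\rm r}=\varnothing$, then $n=0$ and the last factor is $E_\varnothing$. The \textbf{approximate cumulants} are $\widehat E^0=E^0$ and $\widehat E^\ell=\Tc_\ell\widehat E^{\ell-1}$.

\subsection{Histories}

The following definition records the terms produced by iterating \eqref{eq.T}.

\begin{definition}
A \textbf{history} $\Theta$ starts from $s\ge1$ roots $(x_i,v_i)$ at a time $t_\ell$ and is built downward.
\begin{enumerate}
\item \emph{Marks.} At each of the times $t_\ell,\dots,t_0$, every particle present is marked \textbf{real}, \textbf{ghost}, \textbf{defect} or \textbf{closed}. The first two kinds continue into the next layer, and the last two stop. No root is closed at $t_\ell$, ghosts are closed at the bottom of their layer, and all particles stop at $t_0$. Marks other than closed are \textbf{open}.
\item \emph{Motion.} In each layer, particles are added at vertices as in Definition \ref{def.pseudo}, and each is of the same kind as its parent. Real particles collide with each other, and ghosts collide with nothing. The history is admissible if its real part is admissible in every layer. We write $\mathrm d\Theta$ for Lebesgue measure on the roots and the $(u_j,\omega_j,w_j)$, summed over the discrete choices.
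\item \emph{Size and energy.} Let $n$ be the number of vertices and $k\ge s$ the number of open marks. The \textbf{size} is $N=n+k$. The \textbf{energy} is $\Ec=\sum_{i\le s}|v_i|^2+\sum_j|w_j|^2$. It bounds the sum of the squared speeds at any time.
\item \emph{Contacts.} A \textbf{contact} occurs when two particles of either kind are at distance at most $\eps$, except for a parent and its new particle at the time of their vertex.
\item \emph{Tips.} The \textbf{family} of a real or ghost mark consists of that particle and its descendants in the layer just below. The mark is a \textbf{contact tip} if its family takes part in a contact in this layer and is entirely closed at the bottom of it. Let $p_c$ be the number of contact tips and $p_d$ the number of defects. Both count as \textbf{tips}, and $p=p_c+p_d$.
\item \emph{Weight.} For admissible histories we put
\[
W=\eps^{\lceil5^{-d}p_d\rceil}e^{-\beta\Ec/2}\prod_{i\le s}\Psi(x_i)\prod_j|B_j|,
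\]
and $W=0$ for the others.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop.formula}
In the following bounds, the integrals are over histories with $s$ roots at time $t_\ell$ and size at most $\bar N$. If $1\le s\le S_\ell$, then
\begin{equation}\label{eq.form1}
\|\widehat E^\ell_s\|\le\int C_*^kC^n\,W\,\one_{k\le(L+1)p}\dd\Theta.
\end{equation}
If $s\ge1$ and $s+m\le S_{\ell-1}$, then
\begin{equation}\label{eq.form2}
\big\||Q_m|\,|F_{\ell-1}[\widehat E^{\ell-1}]_{[s+m]}|\big\|\le\int C_*^kC^n\,W\,\one_{n\ge m,\ k\le s+Lp}\dd\Theta.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Proof part 1: cancellation.} In \eqref{eq.T}, merge all vertices into one time order. We get an integral over one layer of a history, in which $H_{\rm d},H_{\rm g},H_{\rm r}$ are the defect, ghost and real roots. At the bottom, a set $J$ of real particles receives the factor $E_J$, and all other particles receive $f^{\ell-1}$ and are closed. Each ghost root carries a sign $-1$.

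Call a real or ghost root \emph{idle} if its family is disjoint from $J$ and has no contact. Switch the idle root of smallest label between real and ghost. This changes no trajectory, so it preserves admissibility and the set of idle roots, and it reverses the sign. Hence the terms with an idle root cancel.

Do this in every layer. All integrals converge absolutely, by the Gaussian bounds. The particles that receive $E^0$ are marked as defects. In the remaining histories, each open mark either is a tip or has an open mark among its descendants at the next time $t_i$. So each open mark has a tip at or below it. Distinct marks at the same time have disjoint sets of descendants, so there are at most $p$ open marks at each $t_i$. This gives $k\le(L+1)p$.

In \eqref{eq.form2}, the top layer has $s$ real roots and $m$ vertices, and the argument applies below it. This gives $k\le s+Lp$. In both cases at most $S_i$ particles are present at time $t_i$, so $N\le\bar N$.

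\textbf{Proof part 2: the weight.} The integrand is $\pm\prod_jB_j$ times a factor for the particles that stop: $f^i$ for each closed particle, $g^i$ for each defect with $i\ge1$, and $E^0$ for the defects at $t_0$. For closed particles other than roots, use $|f^i|\le Ae^{-\beta|v|^2}$. For the at most $k$ other particles, use Lemma \ref{lem.bol} and \eqref{eq.init}.

The squared speeds at the stopping times add up to $\Ec$. If root $i$ stops at $\bar x_i$, then
\[
\sum_{i\le s}|\bar x_i-x_i|\le T\sqrt{s\Ec}\le\beta\Ec/2+Cs.
\]
Thus $\prod\Psi(\bar x_i)\le C^se^{\beta\Ec/2}\prod\Psi(x_i)$, and the integrand is at most $C_*^kC^nW$.
\end{proof}

\subsection{The main estimate}

We write $\int_{n,k}$ for the integral over histories with given $\ell,s,n,k$.

\begin{proposition}\label{prop.main}
There are constants $C$ and $C_*$ such that, for every fixed $K\ge1$, all sufficiently small $\eps$, and all $n+k\le\bar N$,
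\[
\int_{n,k}K^pW\dd\Theta\le C_*^k(C\sqrt\tau)^n,\qquad\int_{n,k}\one_{p\ge1}K^pW\dd\Theta\le\eps^{1/(20d)}C_*^k(C\sqrt\tau)^n.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th.main} assuming Proposition \ref{prop.main}]
\textbf{Proof part 1: summing over histories.} Put $\eta=1/(200d)$. In \eqref{eq.form1} we have $p\ge1$ and $1\le K^{p-k/(L+1)}$. In \eqref{eq.form2} we have $1\le K^{p-(k-s)/(L+1)}$. By the choice of $L$, the total factor per vertex is at most $e^{-3}$. Choose $K$ so large that $K^{-1/(L+1)}$ times the total constant per open mark is at most $\eta$. Summing over $n$ and $k\ge s$ gives
\begin{equation}\label{eq.cumbound}
\|\widehat E_s^\ell\|\le2\eps^{1/(20d)}\eta^s,\qquad \big\||Q_m|\,|F_{\ell-1}[\widehat E^{\ell-1}]_{[s+m]}|\big\|\le C_*^se^{-3m},
\end{equation}
in the ranges of Proposition \ref{prop.formula}.

\textbf{Proof part 2: the truncation error.} We show by induction on $\ell$ that
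\begin{equation}\label{eq.err}
\|E_s^\ell-\widehat E_s^\ell\|\le e^{-S_\ell^2}\qquad(s\le S_\ell).
\end{equation}
This is trivial for $\ell=0$. Assume it for $\ell-1$, write $S=S_\ell$, and note that $\log\mu\le C\sqrt S$. Split $E^{\ell-1}$ into $\widehat E^{\ell-1}$ and the error. By \eqref{eq.alpha} and \eqref{eq.cumbound}, for $s+n\le S^6$,
\[
\alpha_{s,n}\le C_*^se^{-3n}+(C_*\mu)^{S^6}e^{-S^{12}}\le C_*^se^{-3n}.
\]
Lemma \ref{lem.trunc} with $m=S^3$ and $\Lambda=S^5$ now gives, for $s\le S$,
\[
\|Q_nf_{s+n}(t_{\ell-1})\|\le C_*^se^{-2n}\quad(n\le S^3),\qquad \Big\|f_s(t_\ell)-\sum_{n\le S^3}Q_nf_{s+n}(t_{\ell-1})\Big\|\le e^{-S^3}.
\]

Insert this truncated series and \eqref{eq.defg} into \eqref{eq.cum}. By Lemma \ref{lem.bol}, a term with $n+\sum n_i$ vertices has norm at most $C_*^Se^{-2(n+\sum n_i)}$. Discarding the terms with more than $S^3$ vertices, we get
\[
\|E^\ell_s-(\Tc_\ell E^{\ell-1})_s\|\le C_*^Se^{-S^3}.
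\]
Since $\|Q_ng\|\le(2\mu)^n\|g\|$, we also have $\|(\Tc_\ell(E^{\ell-1}-\widehat E^{\ell-1}))_s\|\le(C_*\mu)^{S^6}e^{-S^{12}}$. These two bounds prove \eqref{eq.err}.

\textbf{Proof part 3: conclusion.} The case $s=1$ shows that $\|f_1(t)-f(t)\|\to0$ as $\eps\to0$. Hence $\|f(t)\|\le1$. For $s\le\Lg$, the bounds \eqref{eq.cumbound} and \eqref{eq.err} and the identity \eqref{eq.cum} give
\[
\|f_s(t)-f(t)^{\otimes s}\|\le\sum_{j=1}^s\binom sj\|E_j^L\|\le2\eps^{1/(20d)}(1+\eta)^s+2^se^{-S_L^2}\le\eps^{1/(25d)}.
\]
The function $f_s(t)$ vanishes outside $\Dc_s$, and no constant depends on $t$. This is the theorem.
\end{proof}

\section{Reduction to a branching process}\label{sec.yule}

\begin{definition}[Random histories]
Fix $\ell$ and $s$, and let $M$ be the probability density proportional to $e^{-\beta|v|^2/8}$. The law $\Pf$, with expectation $\Ef$, is defined as follows.
\begin{enumerate}
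\item \emph{The skeleton.} Going downward, each particle present becomes a parent at rate $1/\tau$. Each vertex is declared a gain or a loss by a fair coin. Each mark is uniform among those allowed.
\item \emph{The variables.} The roots and vertices are called \textbf{sources}. Given the skeleton, they carry independent variables $\xi$. For a root, $\xi=(x_i,v_i)$ has density proportional to $\Psi(x)M(v)$. For a vertex, $\xi$ consists of a uniform axis $\pm\omega_j$ and a velocity $w_j$ with density $M$.
\item \emph{The motion.} We orient $\omega_j$ so that $B_j$ has the declared sign. If admissibility fails, the motion is abandoned from that time on.
\end{enumerate}
\end{definition}

The oriented vector $\omega_j$ is uniform on the sphere. The total lifetime of the particles is at most $\tau N$, and there are at most $n+2k$ marks. So on admissible histories $\Pf$ has a density $\pi$ with respect to $\mathrm d\Theta$, and
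\begin{equation}\label{eq.density}
C_*^{-k}(C\tau)^{-n}e^{-\beta\Ec/8}\prod_{i\le s}\Psi(x_i)\le\pi\le C_*^N\prod_{i\le s}\Psi(x_i).
\end{equation}

A quantity attached to a particle at time $u$ is \textbf{predictable} if it is determined by the skeleton and the variables strictly above $u$. The \textbf{length} of a set of pairs (particle, time) is its total time measure. A vertex lies in the set if the pair $(a_j,u_j)$ does.

\begin{lemma}\label{lem.rate}
If $\lambda_a(u)\ge0$ is predictable, then
\begin{equation}\label{eq.rate}
\Ef\Big[\prod_j\big(1+\lambda_{a_j}(u_j)\big)\exp\Big(-\frac1\tau\int\sum_a\lambda_a(u)\dd u\Big)\Big]\le1.
\end{equation}
Consequently, for a predictable set and any $\Gamma,m>0$,
\begin{equation}\label{eq.poisson}
\Pf(\text{the set has length at most $\Gamma$ and contains at least $m$ vertices})\le\big(e\Gamma/(m\tau)\big)^m.
\end{equation}
\end{lemma}

\begin{proof}
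The left side of \eqref{eq.rate} is the probability that the process with branching rates $(1+\lambda_a)/\tau$ has finitely many vertices. For \eqref{eq.poisson}, take $\lambda=m\tau/\Gamma$ on the set and $\lambda=0$ elsewhere.
\end{proof}

For $N\le\bar N$, let $\Ac_N$ be the event that the history is admissible, has size $N$, and has all $|v_i|$ and $|w_j|$ at most $\bar N$. On this event $\Ec\le R^2$, so all speeds are at most $R$.

\begin{proposition}\label{prop.rare}
Fix $\kappa,\eta>0$. For small $\eps$ and all $N\le\bar N$,
\[
\Pf(\Ac_N,\ p_c\ge1)\le\eps^{1/(5d)},\qquad\Pf(\Ac_N,\ p_c\ge\kappa N)\le\eta^N.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop.main} assuming Proposition \ref{prop.rare}]
Let $Y=e^{-\beta\Ec/4}\prod_j|B_j|$ on admissible histories with the given $n$ and $k$, and $Y=0$ otherwise. By \eqref{eq.density},
\[
K^pW/\pi\le C_*^k(C\tau)^n\cdot\eps^{\lceil5^{-d}p_d\rceil}K^{p_d}\cdot K^{p_c}e^{-\beta\Ec/8}\cdot Y.
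\]
We have $B_j^2\le(1+|w_j|^2)(1+|v_{a_j}|^2)$, where $v_{a_j}$ is the velocity of the parent just above $u_j$. Hence $Y^2\le C^ne^{-\beta\Ec/4}\prod_j(1+|v_{a_j}|^2)$. Apply \eqref{eq.rate} with $\lambda_a=\beta\tau|v_a|^2/(4T)$. The exponential there is at least $e^{-\beta\Ec/4}$, and $1+|v_a|^2\le(C/\tau)(1+\lambda_a)$. So
\[
\Ef Y^2\le(C/\tau)^n.
\]

The factor $\eps^{\lceil5^{-d}p_d\rceil}K^{p_d}$ is at most $1$, and at most $\eps^{1/2}$ if $p_d\ge1$. Where $Y\neq0$ but $\Ac_N$ fails, we have $K^{p_c}e^{-\beta\Ec/8}\le K^{\bar N}e^{-\beta\bar N^2/8}\le\eps$. On $\Ac_N$, use Proposition \ref{prop.rare} with $K^{4\kappa}\le2$ and $\eta=K^{-4}$ to get
\[
\Ef[\one_{\Ac_N}K^{4p_c}]\le2^N+1\le3^N.
\]
H\"older's inequality with exponents $(2,4,4)$, applied to $Y$, $K^{p_c}$ and an indicator, now gives both bounds. In the second bound, the case $p_c\ge1$ contributes $\Pf(\Ac_N,\,p_c\ge1)^{1/4}\le\eps^{1/(20d)}$.
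\end{proof}

\section{Estimating the number of crowded vertices}\label{sec.crowd}

\begin{definition}
Let $m(u)$ be the number of particles that have another particle within distance $r$ at time $u$. A particle is \textbf{crowded} at time $u$ if, just above $u$, it is one of these, or if the history has a vertex in $(u,u+h]$. This defines a predictable set, and a vertex is crowded if it lies in this set.
\end{definition}

We begin with the bound on the total impulse. A bound of this order was proved by Serre \cite{Ser} using compensated integrability. The version we need follows from a convexity computation of Morawetz type.

\begin{lemma}\label{lem.impulse}
In a motion of at most $N$ hard spheres with speeds at most $R$, the impulses of all collisions add up to at most $N^2R$.
\end{lemma}

\begin{proof}
The derivative of $\sum_{i<j}|x_i-x_j|$ is bounded in absolute value by $N^2R$, and it is nondecreasing during free motion. At a collision of $i$ and $j$ with $x_j-x_i=\eps\omega$, it jumps by
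\[
2|B|+|B|\sum_{l\ne i,j}\omega\cdot\Big(\frac{x_j-x_l}{|x_j-x_l|}-\frac{x_i-x_l}{|x_i-x_l|}\Big).
\]
Each term of the sum is nonnegative, because $x\mapsto|x-x_l|$ is convex.
\end{proof}

\begin{lemma}\label{lem.close}
For every time $u$ and every $m>0$, we have $\Pf(\Ac_N,\ m(u)\ge m)\le\Lg^{C_*N}\eps^{m/20}$.
\end{lemma}

\begin{proof}
\textbf{Proof part 1: change of variables.} Only the part of the history above $u$ matters. Its marks, its parents, its signs and the layers of its vertices can be chosen in at most $\Lg^{C_*N}$ ways. Fix one choice, with $n$ vertices. Let $\Bc$ be the set of admissible partial histories of this type with energy at most $R^2$ and $m(u)\ge m$.

Given the skeleton, its own axis and the variables above it, $|B_j|$ is the modulus of a Gaussian of fixed variance. So $\Ef[\one_\Bc\prod|B_j|^{-1/2}]\le C^N$, and H\"older's inequality gives
\begin{equation}\label{eq.holder}
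\Pf(\Bc)\le C^N\,\Ef\Big[\one_\Bc\prod_jB_j^2\Big]^{1/5}.
\end{equation}
Let $Z$ list the states of the $s+n$ particles at their lower ends, that is, at time $u$ or at the time when they stop. The upper bound in \eqref{eq.density} holds for partial histories too. Together with \eqref{eq.flux}, it gives
\begin{equation}\label{eq.mult}
\Ef\Big[\one_\Bc\prod_jB_j^2\Big]\le C_*^N\mu^n\int\sum_{\Theta\in\Bc\text{ ending at }Z}\ \prod_j|B_j|\prod_{i\le s}\Psi(x_i)\dd Z.
\end{equation}
Here, as before, $x_i$ is the position of root $i$ at time $t_\ell$.

\textbf{Proof part 2: removing the sum.} Read the history upward. A \emph{meeting} for vertex $j$ is a time, in the layer of $j$, at which particles $s+j$ and $a_j$ are at distance $\eps$ and approach each other. Its impulse is defined as for a collision. In this layer the two particles are both real or both ghosts.

The impulses of the meetings for $j$ add up to at most $V=CN^3R$. For real particles, apply Lemma \ref{lem.impulse} between consecutive vertices. For ghosts, there is at most one meeting between consecutive vertices.

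For $\lambda\in[0,V]^n$, define a deterministic upward motion starting from $Z$. The particles appear at the prescribed times and move as their marks prescribe. Particle $s+j$ is removed, with the prescribed sign, at the first meeting at which the accumulated impulse of the meetings for $j$ exceeds $\lambda_j$.

A given $\Theta\in\Bc$ ending at $Z$ is reproduced exactly when each $\lambda_j$ lies in a certain interval of length $|B_j|$. Hence the integral in \eqref{eq.mult} equals
\begin{equation}\label{eq.lambda}
\int_{[0,V]^n}\int\one\{\text{the motion defined by $(Z,\lambda)$ belongs to }\Bc\}\prod_{i\le s}\Psi(x_i)\dd Z\dd\lambda.
\end{equation}

\textbf{Proof part 3: integrating the positions.} Fix $\lambda$ and the velocities in $Z$. Together they range over a set of volume at most $\Lg^{C_*N}$.

We build an ordered forest on the particles. Begin with a spanning forest of the graph of pairs within distance $r$ at time $u$. It has $m'\ge m/2$ links. Then go upward, and add a link whenever two particles in different components come within distance $\eps$. Each added particle touches its parent, so every final component contains a root. The forest therefore has at least $n$ links. There are at most $\Lg^{C_*N}$ ordered forests; fix one.

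As position variables, take the difference of the positions in $Z$ along each link, and the position in $Z$ of one root in each final component. This change of variables has Jacobian $1$. Each of the first $m'$ differences lies in a ball of radius $r$.

Now consider a later link. Until it forms, the two components that it joins have touched nothing outside themselves, so they move as they would in isolation. Their isolated motions are determined, up to translation, by the earlier differences. The new difference must therefore lie within $\eps$ of a determined curve of length at most $2RT$. This is a set of volume at most $CR/\mu$.

Integrate first over the translations of the final components, using $\int\Psi\le C$ for the chosen roots and $\Psi\le C$ for the others. Then integrate over the differences, from last to first. The result is at most $(CR)^N\mu^{-n}(\mu r^d)^{m'}$. So \eqref{eq.lambda} is at most $\Lg^{C_*N}\mu^{-n}\eps^{m/4}$. Inserting this into \eqref{eq.mult} and \eqref{eq.holder} proves the lemma.
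\end{proof}

\begin{proposition}\label{prop.crowd}
Fix $\gamma,\eta>0$. For small $\eps$ and all $N\le\bar N$,
\[
\Pf(\Ac_N,\ \text{at least $\gamma N$ vertices are crowded})\le\eta^N.
\]
\end{proposition}

\begin{proof}
Let $\gamma'>0$. By \eqref{eq.poisson}, the case in which the crowded set has length at most $3\gamma'N$ contributes at most $(3e\gamma'/(\gamma\tau))^{\gamma N}$. Fix $\gamma'$ so that this is at most $(\eta/2)^N$.

The crowded set has length at most $\int m(u)\dd u+N^2h$. So in the remaining case $\int m(u)\dd u\ge2\gamma'N$. Since $m(u)\le N$, we then have $m(u)\ge\gamma'N/T$ on a set of times of measure at least $\gamma'$. By Markov's inequality and Lemma \ref{lem.close}, this has probability at most
\[
(T/\gamma')\,\Lg^{C_*N}\eps^{\gamma'N/(20T)}\le(\eta/2)^N.\qedhere
\]
\end{proof}

\section{Estimating the number of contacts}\label{sec.contact}

\subsection{Fans}

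\begin{definition}
Cut the path of each particle at the vertices in which it takes part, and call the pieces \textbf{edges}. They form a binary forest with at most $2N$ edges. Each vertex has one incoming edge above it and two outgoing edges below it.
\begin{enumerate}
\item \emph{Fresh edges.} The fresh edge of a root is its first edge. At a gain, both outgoing edges are fresh. At a loss, only the edge of the new particle is fresh. The \textbf{ray} of a fresh edge is the straight motion with which it starts, continued downward.
\item \emph{Fans.} The \textbf{fan} $F_j$ of a source $j$ consists of its fresh edges and all edges that descend from them. The \textbf{sources of the fan} are $j$ and the vertices whose incoming edge lies in $F_j$. A fan has a contact if one of its edges takes part in one.
\end{enumerate}
\end{definition}

All these notions, apart from rays and contacts, depend only on the skeleton. Disjoint fans have disjoint sets of sources.

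\begin{lemma}\label{lem.ray}
Let $j$ be a source. If it is a vertex, fix its time, its sign and the state $(x,v)$ of its parent. The following probabilities are taken in $\xi_j$ alone.
\begin{enumerate}
\item The velocity of a ray of $j$ lies in a given set $U$ with probability at most $C|U|^{1/d}$.
\item Let $b$ be a given motion with speed at most $R$, on a subinterval of $[0,T]$. Consider the event that a ray of $j$ has speed at most $R$ and comes within $\eps$ of $b$, at a time at most $u_j-h$ if $j$ is a vertex. It has probability at most $CR^2\eps^{1/(4d)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a root or a loss, the velocity has density $M$. For a gain with given axis, $v'-v$ has a bounded density on the line $\Rb\omega$, and $w'-v$ has a bounded density on the hyperplane $\omega^\perp$. Averaging over the axis, we see that $v'-v$ and $w'-v$ have densities at most $C|y|^{1-d}$ and $C|y|^{-1}$ on $\Rb^d$. Both integrate to at most $C|U|^{1/d}$ over a set of measure $|U|\le1$.

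(2) For a root with given velocity, the position must lie in a tube of volume at most $CR\eps^{d-1}$, and its density is bounded.

For a vertex, extend $b$ to all times by keeping it at rest outside its interval. Suppose a ray with velocity $v_*$ is within $\eps$ of $b$ at time $u_j-\sigma$, where $\sigma\ge h$. The ray starts within $\eps$ of $x$. So for $i=\lceil\sigma/\eps\rceil$ we have
\[
|x-i\eps v_*-b(u_j-i\eps)|\le4R\eps.
\]
Thus $v_*$ lies in a fixed union of balls of radii $4R/i$, with $i\ge h/\eps$. This union has volume at most $CR^d(\eps/h)^{d-1}$. Since $\eps/h=4R\eps^{1/(2d)}$ and $(d-1)/d\ge1/2$, the claim follows from (1).
\end{proof}

\subsection{Exposing disjoint fans}

\begin{lemma}\label{lem.expose}
Let $q\ge1$. Consider the event that $\Ac_N$ holds, at most $q/8$ vertices are crowded, and some $q$ disjoint fans each have a contact. Its probability is at most $\Lg^{C_*N}\eps^{q/(16d)}$.
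\end{lemma}

\begin{proof}
Condition on the skeleton, and fix the $q$ fans, which can be chosen in at most $2^N$ ways. Restrict the law of each variable to $|v_i|\le\bar N$ or $|w_j|\le\bar N$. This leaves a product measure whose factors have mass at most $1$, and all speeds below are at most $R$. The edges and sources outside the $q$ fans form the \emph{trunk}.

\textbf{Proof part 1: hiding fans.} For a subset $I$ of the $q$ fans, call the other fans \emph{hidden}. Let $\Theta_I$ be the motion built from the same data, with all edges of the hidden fans treated as ghosts. It has three properties.
\begin{enumerate}
\item[(a)] The motion of the trunk and of the fans in $I$ depends only on their own variables. The motion of a hidden fan depends only on these and on its own variables.
\item[(b)] If $j$ is a source of a hidden fan, then the edges outside $F_j$ do not depend on $\xi_j$.
\item[(c)] $\Theta_I$ agrees with the true history $\Theta$ from the top down to the first contact of a hidden fan.
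\end{enumerate}

For $I\subset I'$, let $\mathcal H(I,I')$ be the following event for $\Theta_I$. Some source $j$ of a fan in $I'\setminus I$ has a ray that comes within $\eps$ of an edge $b\notin F_j$, where $b$ belongs to the trunk or to a fan in $I'$. If $j$ is a vertex, this must happen at a time at most $u_j-h$.

By (a), this event depends only on the variables of the trunk and of $I'$. By (b) and Lemma \ref{lem.ray}, its measure, given the variables of the trunk and of $I$, is at most
\begin{equation}\label{eq.delta}
\delta=CN^2R^2\eps^{1/(4d)}.
\end{equation}

\textbf{Proof part 2: one step.} Suppose all $q$ fans have a contact. Start with $I=\varnothing$. Going downward in $\Theta$, let $\sigma$ be the time of the first contact that involves a hidden fan, say between edges $a$ and $b$. Let $I'$ be $I$ together with the one or two hidden fans involved.

For an edge in a hidden fan, consider the last source, going downward, at which its particle started a fresh edge. This is a source of the same fan. The particle has followed the corresponding ray down to time $\sigma$, since it has had no collision. Name the two edges so that $a$ is hidden and, if both are hidden, the source $j$ of $a$ is not above that of $b$.

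We claim that $b\notin F_j$. Otherwise $j$ would also be the source of $b$. The two particles would then follow the two rays of a gain, and these separate.

Call the step \emph{prompt} if $j$ is a vertex and $u_j-\sigma<h$. If the step is not prompt, then $\mathcal H(I,I')$ holds, by (c).

If the step is prompt, we claim that $j$ is crowded or the next vertex lies in $[\sigma,u_j)$ and so is crowded. Suppose neither holds. Then no particle is added during $[\sigma,u_j)$, and the two particles leaving $j$ stay at distance more than $r-\eps-2Rh>\eps$ from all others. They therefore move straight and separate, which contradicts the contact at time $\sigma$.

\textbf{Proof part 3: iteration.} Replace $I$ by $I'$ and repeat until no fan is hidden. This takes at least $q/2$ steps, and different steps have different sources $j$. Each crowded vertex accounts for at most two prompt steps. So at least $q/4$ steps are not prompt.

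There are at most $(2q)^{2q}$ choices for the chain of sets $I$ and for the steps that are not prompt. Fix one, and integrate the variables of the fans in the reverse order of the chain. Each step that is not prompt contributes a factor $\delta$, so the measure is at most $\delta^{q/4}$. Since $q\le N\le\bar N$, the lemma follows.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Proposition \ref{prop.rare}]
\textbf{Proof part 1: one contact.} Use the notation of the previous proof, with the $s$ fans of the roots. Then $\Theta_\varnothing$ consists of ghosts only, so its edges are straight. If $p_c\ge1$, there is a first contact, and we perform one step.

If this step is not prompt, then $\mathcal H(\varnothing,I')$ holds, with $I'$ the set of all $s$ fans. This has probability at most $\delta$. If it is prompt, then $\Theta$ has a crowded vertex at or above its first contact. By (c), $\Theta_\varnothing$ has a crowded vertex as well.

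Take two edges of $\Theta_\varnothing$ that are present at the same time, and let $j$ be the lower of their sources, defined as above. Either one velocity belongs to a ray of $j$ and the other is independent of $\xi_j$, or they belong to the two rays of a gain. In the latter case their relative speed is $|w_j-v_{a_j}|$. By Lemma \ref{lem.ray}(1), outside an event of probability $CN^2\sqrt r$ all such relative speeds exceed $\sqrt r$.

Two edges with such a relative speed stay within distance $r$ for a time at most $2\sqrt r$. The crowded set of $\Theta_\varnothing$ then has length at most $CN^2\sqrt r$. By \eqref{eq.poisson} with $m=1$, it contains a vertex with probability at most $C_*N^2\sqrt r$. Altogether,
\[
\Pf(\Ac_N,\ p_c\ge1)\le\delta+C_*N^2\sqrt r\le\eps^{1/(5d)}.
\]

\textbf{Proof part 2: many contacts.} Suppose $p_c\ge\kappa N$. Regard the contact tips as points on the edges. None of them descends from another, since there is no open mark below a contact tip. So the paths from the roots to these tips form a binary forest with $p_c$ leaves. If it has $s'$ components, it has $p_c-s'$ branch points.

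Select each branch point that has no other branch point below it, and the root of each component that has no branch point. Let $q\ge s'$ be the number of selected sources. Their fans are disjoint. Each of these fans contains the whole family of a contact tip, and so has a contact. Moreover, every branch point lies on one of the $q$ paths from the roots to the selected sources.

Let $0<\gamma\le\kappa/2$. If $q\le\gamma N$, these paths have total length at most $\gamma NT$ and contain at least $\kappa N/2$ vertices. Number the edges in the order in which they appear. Each fixed subset of $[2N]$ then defines a predictable set. By \eqref{eq.poisson}, this case has probability at most
\[
4^N(2e\gamma L/\kappa)^{\kappa N/2}.
\]
Fix $\gamma$ so that this is at most $(\eta/3)^N$.

If $q>\gamma N$, then some $\lceil\gamma N\rceil$ disjoint fans each have a contact. By Proposition \ref{prop.crowd}, the case of at least $\gamma N/8$ crowded vertices has probability at most $(\eta/3)^N$. By Lemma \ref{lem.expose}, the remaining case has probability at most
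\[
\Lg^{C_*N}\eps^{\gamma N/(16d)}\le(\eta/3)^N.
\]
Adding the three cases proves Proposition \ref{prop.rare}, and with it Theorem \ref{th.main}.
\end{proof}

\end{document}
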